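\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bdry}{\partial}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\EH}{\mathit{EH}}
\newcommand{\tEH}{\widetilde{\mathit{EH}}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\s}{\vskip.1in}
\newcommand{\n}{\noindent}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\numberwithin{equation}{section}

\begin{document}

\title[A lift of the contact invariant]{A lift of the contact invariant in sutured Floer homology}
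\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We lift the contact class of Honda, Kazez and Mati\'c to an invariant
defined over $\F_2[t,v]$. The lift vanishes on overtwisted contact
structures and is nonzero on every universally tight one.
\end{abstract}

\maketitle

This paper refines the contact class
$\EH(M,\Gamma,\xi)\in\SFH(-M,-\Gamma)$, which Honda, Kazez and
Mati\'c~\cite{HKM} attach to a contact 3-manifold with convex
boundary, so that it no longer vanishes on any universally tight
contact structure. The reader is expected to know convex surfaces,
partial open books \cite{HKM}, and the cylindrical form of Heegaard
Floer homology \cite{L1}. Contact manifolds with boundary are compact
unless we say otherwise, and have no closed components. A closed
manifold is treated by removing a Darboux ball. We work over
$\F=\Z/2\Z$.

The class $\EH$ is zero when $\xi$ is overtwisted, but the converse
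fails badly. Ghiggini~\cite{Gh} found universally tight structures
with vanishing class. Giroux torsion always kills it \cite{GHV}, and
separating Giroux torsion does so even with twisted coefficients
\cite{GH}. Massot~\cite{Ma} gave universally tight examples without
torsion.

To see further, Kutluhan, Mati\'c, Van Horn-Morris and
Wand~\cite{KMVW}, following Hutchings' appendix to \cite{LW}, filtered
the differential by the topology of the curves that it counts. Their
{\em spectral order} was extended to manifolds with convex boundary by
Juh\'asz and Kang~\cite{JK}. It is zero for overtwisted structures and
infinite for Stein fillable ones, and they asked to what extent its
vanishing implies overtwistedness. In a different direction,
Lipshitz~\cite{L1,L2} deformed the Heegaard Floer differential by
counting curves with double points. We use both deformations at once.
The variable $t$ records the topology of a curve and the variable $v$
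its double points. Put $\Lambda=\F[t,v]$.

\begin{thm}\label{thm: main}
Let $\xi$ be a contact structure on $M$ with convex boundary and
dividing set $\Gamma$. There is an ideal
$I(M,\Gamma,\xi)\subset\Lambda$ which is an invariant of $\xi$ and is
determined by any one partial open book with any one basis. The class
$\tEH(M,\Gamma,\xi)$ of $1$ in $\Lambda/I(M,\Gamma,\xi)$ has the
following properties.
\be
\item Let $t$ act on $\SFH(-M,-\Gamma)$ by $1$ and $v$ by $0$. There
is a $\Lambda$-linear map $\Lambda/I\to\SFH(-M,-\Gamma)$ which takes
$\tEH$ to $\EH$.
\item If $\xi$ is overtwisted, then $\tEH=0$.
\item If $\xi$ is universally tight, then $\tEH\neq0$. More
precisely, $I\subset(t,v-1)$.
\item If $M'$ is a submanifold of $M$ with convex boundary, or is
obtained from $M$ by Legendrian surgery, then $I(M')\subset I(M)$. In
particular, $\tEH(M)\neq0$ implies $\tEH(M')\neq0$.
\ee
\end{thm}

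The main point is (3). It says that the vanishing of the lifted class
produces an overtwisted disk in a cover.

\begin{cor}\label{cor: covers}
A contact structure is universally tight if and only if $\tEH\neq0$
for all of its finite covers.
\end{cor}

\begin{cor}\label{cor: surgery}
Legendrian surgery on a link in a universally tight contact
3-manifold with convex boundary yields a tight contact manifold.
\end{cor}

The words ``universally tight'' cannot be replaced by ``tight'' in
either (3) or Corollary~\ref{cor: surgery}. Honda~\cite{Ho}
constructed a tight handlebody with an overtwisted Legendrian surgery,
so no invariant satisfying (2) and (4) is nonzero on all tight
structures. Legendrian surgery on closed manifolds is the subject of
Wand's paper \cite{Wa}, whose results we do not use. We do not address
integer coefficients.

At $t=0$, $v=1$ our complex counts immersed polygons and resembles the
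contact homology algebra of \cite{EGH}, although no comparison is
needed or proved here. To prove (3) we show that, in the universal
cover, this complex has in the limit no homology in negative degrees
and only the contact class in degree zero. The method of acyclic
models \cite{EM} then yields a cocycle which is invariant under deck
transformations and takes the value $1$ on the contact generator.

Section~\ref{section: prelim} contains the contact topology. The ideal
is defined in Section~\ref{section: defn} and shown to be an invariant
in Section~\ref{section: well-defined}. Parts (1), (2) and (4) are
proved in Section~\ref{section: properties}, and part (3) in
Section~\ref{section: ut}. We end with examples in
Section~\ref{section: examples}.

\section{Contact structure preliminaries}\label{section: prelim}

We write a partial open book as $(S,P,h)$, where $h:P\to S$ is the
monodromy. The arcs of $\bdry P$ which run through the interior of $S$
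form the {\em frontier} of $P$. We also allow ordinary open books
$(S,h)$, for which $P=S$, and for these the page may be noncompact.
All of these are called {\em books}.

The manifold of a book is $H\cup H'$, where $H=S\times[0,\frac12]$ and
$H'=P\times[\frac12,1]$, the intervals over $\bdry S$ are collapsed,
and $(p,1)\sim(h(p),0)$. Both $H$ and $H'$ are standard neighborhoods
of Legendrian graphs. We call such neighborhoods {\em product
handlebodies}. Conversely, a splitting into product handlebodies along
a convex surface gives a book, provided that $H'$ meets the boundary
only in disks centered on $\Gamma$. A union of product handlebodies
along disks, each of which meets the dividing set in one arc, is again
a product handlebody.

A {\em sub-book} is a triple $(S_0,P_0,h)$, where $S_0$ is a compact
surface cut out of $S$ by arcs, $P_0\subset P\cap S_0$, and
$h(P_0)\subset S_0$. It presents the submanifold
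$(S_0\times[0,\frac12])\cup(P_0\times[\frac12,1])$, whose boundary is
convex after rounding.

A {\em filling system} is a locally finite set $\A$ of disjoint arcs
in $P$, with endpoints on $\bdry S$, which cuts $P$ into disks with at
most one frontier arc each. A basis in the sense of \cite{HKM} is a
filling system. We thicken the arcs $e\in\A$ to disjoint bands
$e\times(-1,1)$, and call the arcs $e\times\{s\}$ {\em copies} of
$\A$.

The {\em stabilization} along an arc $c\subset S$ adds a 1-handle
along $\bdry c$ to both $S$ and $P$, and replaces $h$ by
$\tau_\gamma\circ h$. Here $\gamma$ is the union of $c$ and the core
of the handle, and $\tau_\gamma$ is the positive Dehn twist.

We use the following results from \cite{HKM}, which extend the work of
Giroux~\cite{Gi}.

\be
\item[(G1)] $(M,\Gamma,\xi)$ has a {\em skeleton}, that is, a
Legendrian graph $K$ with endpoints on $\Gamma$ such that $H'=N(K)$
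and $H=M-N(K)$ define a partial open book (Theorem 1.1). We call the
disks $N(K)\cap\bdry M$ the {\em feet} of $K$.
\item[(G2)] Two disjoint skeleta have a common extension, obtained
from each of them by adding Legendrian arcs one at a time. Each new
arc is parallel to an arc in the boundary of the current complement
which meets the dividing set only at its ends, and adding it
stabilizes the book (Theorem 1.2 and Section 3).
\item[(G3)] Any two partial open books of $(M,\Gamma,\xi)$ are joined
by stabilizations and destabilizations along arcs each of which is
disjoint from some basis (from (G2), Lemma 3.4 and Proposition 3.6).
\ee

Let $M^+$ be $M$ with an invariant end $\bdry M\times[0,\infty)$
attached. A contact flow carries each compact subset of $M^+$ into
$M$, so $M^+$ is universally tight if $M$ is.

\begin{lemma}\label{lemma: extend}
Every partial open book of $M$ is a sub-book of an open book of $M^+$
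with noncompact page. If $M'\subset\operatorname{int}M$ has convex
boundary, then every partial open book of $M'$ is a sub-book of one of
$M$.
\end{lemma}

\begin{proof}
We iterate the construction in the proof of \cite[Theorem 4.5]{HKM}.
Put $Y_0=M$ and $Y_j=\bdry M\times[j-1,j]$ for $j\geq1$. Let $K_0$ be
the given skeleton, and choose skeleta $K_j\subset Y_j$ so that all
feet are disjoint. For even $j$, assign $N(K_j)$ to $H'$ and its
complement to $H$. For odd $j$, do the opposite. Then $H$ and $H'$ are
unions of product handlebodies along feet, and they give the required
book. For the second statement use three layers: $M'$, the complement
of $M'$ and of a collar of $\bdry M$, and that collar.
\end{proof}

A {\em punctured ball} is the complement in $S^3$ of finitely many
open balls with disjoint closures. The universal cover of a connected
$M^+$ is exhausted by punctured balls, each in the interior of the
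next. This follows from the prime decomposition, since the interior of
an irreducible summand is covered by $\R^3$ or $S^3$ \cite{Wal,MT}.

\begin{lemma}\label{lemma: separate}
Let $(S,h)$ be an open book of a noncompact tight contact manifold $U$
which is exhausted by punctured balls, and let $S_1\subset S$ be
compact. After finitely many stabilizations and destabilizations along
arcs disjoint from $S_1$, the set $S_1$ lies in a compact subsurface
$S_B$ such that $S_B$ is cut off by arcs fixed by the monodromy, and
the open book with page $S_B$ supports the tight $S^3$.
\end{lemma}

\begin{proof}
Take a large punctured ball $B\supset S_1\times[0,1]$ with convex
boundary. By tightness each sphere in $\bdry B$ has one dividing
curve, and capping off $B$ gives the tight $S^3$ \cite{El}.

Let $X\subset S$ be the projection of $\bdry B$. Choose a sub-book
$(S_Z,P_Z,h)$ such that $P_Z$ is a neighborhood of $X\cup h^{-1}(X)$.
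If $B$ is large enough, $X$ misses any given compact set, so we may
take $S_Z$ disjoint from $S_1$. The submanifold $Z$ presented by this
sub-book contains $\bdry B$ in its interior.

The closures $H_{\rm out}$ of $H-Z$ and $H'_{\rm out}$ of $H'-Z$ are
product handlebodies. The first meets $\bdry Z$ in disks centered on
the dividing set, which we may take to be as small as we like. Hence
any skeleton $K$ of $Z$ whose feet miss these disks defines an open
book of $U$, with handlebodies
$$(Z-N(K))\cup H_{\rm out}\quad\mbox{and}\quad N(K)\cup H'_{\rm out}.$$
The original book arises in this way. The arcs in (G2), and the
boundary arcs parallel to them, can be made to miss the small disks.
So (G2), applied in $Z$, shows that any two such books of $U$ are
related by stabilizations and destabilizations along arcs in the page
of $Z$. These arcs are disjoint from $S_1$.

The spheres of $\bdry B$ separate, so they exhibit $Z$ as a contact
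connected sum. Choose a book for each summand and form boundary
connected sums. By \cite{Co} this is a partial open book of $Z$ in
which each sphere is the suspension of a fixed arc. In the resulting
book of $U$, these arcs cut off the page of $B$ capped off.
\end{proof}

\section{Definition of the lifted class}\label{section: defn}

A {\em diagram} in a book $(S,P,h)$ is a finite set
$F=\{a_1,\dots,a_n\}$ of disjoint arcs in $P$ with endpoints on
$\bdry S$. Parallel and boundary-parallel arcs are allowed. Put
$b_i=h(a_i)$. We isotop $h$ rel boundary so that the $b_i$ are
transverse to the $a_j$, and $b_i$ leaves each of its endpoints to the
right of $a_i$.

As in \cite{HKM}, attach to $S$ one band for each arc. In this band
$a_i$ and $b_i$ close up to curves $\alpha_i$ and $\beta_i$ which
cross once, at a point $x_i$. The result is the sutured Heegaard
diagram $(\Sigma,\beta,\alpha)$ of the sub-book $(S,N(F),h)$. If $S$
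is noncompact we first pass to a large compact subsurface. We draw
everything on $S$, where both endpoints of $a_i$ represent $x_i$.

A component of $S-\bigcup(a_i\cup b_i)$ is a {\em boundary region} if
it contains an interval of $\bdry S$, and is {\em interior} otherwise.
All domains have multiplicity zero on the boundary regions. The region
between $a_i$ and $b_i$ at an endpoint is a {\em wedge}. The two
wedges are opposite quadrants at $x_i$, and the other two quadrants
are boundary regions.

A generator $\y$ consists of a permutation $\sigma$ and points
$y_i\in b_i\cap a_{\sigma(i)}$. Its {\em cycles} are the subsets of
$\y$ corresponding to the cycles of $\sigma$, and $|\y|$ is their
number. The {\em contact generator} is $\x=(x_1,\dots,x_n)$. The
oriented boundary of a domain from $\y$ to $\z$ runs from $\y$ to $\z$
along the $a_i$, and back along the $b_i$. For a nonnegative domain,
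\begin{equation}\label{eq: wedge}
\mbox{the sum of the two wedge multiplicities at $x_i$ is }
\begin{cases}1&\mbox{if } x_i\in\z-\y,\\ 0&\mbox{otherwise,}\end{cases}
\end{equation}
and $x_i\in\y$ implies $x_i\in\z$. A periodic domain has opposite
multiplicities in the two wedges, and vanishes if all of these do. So
the diagram is weakly admissible.

Let $u:X\to\Sigma\times[0,1]\times\R$ be a holomorphic curve from $\y$
to $\z$ with smooth source and domain $D$. We do not require $u$ to be
embedded, and we write $\delta(u)\geq0$ for its number of double
points. Its Fredholm index is
\begin{equation}\label{eq: index}
\operatorname{ind}(u)=n-\chi(X)+2e(D)=\mu(D)-2\delta(u),
\end{equation}
where $e$ is the Euler measure and $\mu$ the Maslov index
\cite{L1,L2}. Put
$$J(u)=\tfrac12\bigl(n-\chi(X)+|\y|-|\z|\bigr).$$
Gluing $n$ strips to $\bdry X$, one for each $i$, gives a branched
cover of an annulus whose boundary circles are the cycles of $\y$ and
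$\z$. Then $J(u)=\sum(g+p-1)$, summed over the components of this
cover, where $g$ is the genus and $p\geq1$ is the number of cycles of
$\y$ in the component. So $J(u)$ is a nonnegative integer; $2J$ is the
quantity $J_+$ of \cite{KMVW}.

Let $C(F)$ be the free $\Lambda$-module on the generators, with
$$\bdry\y=\sum_{\operatorname{ind}(u)=1}t^{J(u)}v^{\delta(u)}\,\z,$$
where the sum is over curves $u$ from $\y$ to some $\z$, modulo
translation. We use a generic almost complex structure close to a
split one. For $t=1$ this is the complex with double points of
\cite[Section 14]{L1} and \cite{L2}. Since $J$ is additive under
gluing, the proof that $\bdry^2=0$ is unchanged. For $v=0$ we obtain
the filtered complex of \cite{KMVW,JK}, and for $(t,v)=(1,0)$ the
sutured Floer complex.

By \eqref{eq: wedge}, a curve is trivial at each $x_i\in\y$. Hence
$\bdry\x=0$. Moreover, if $F\subset F'$, then adding the missing
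points $x_i$ identifies $C(F)$ with a subcomplex of $C(F')$.

\s\n{\bf Definition.} $I(S,P,h)\subset\Lambda$ is the ideal generated
by the annihilators of $[\x]\in H_*(C(F))$, for all diagrams $F$ in
the book.

\s We need three facts about these complexes. The first two are
standard.

\begin{lemma}\label{lemma: isotopy}
An isotopy of a diagram $F$, or a change of almost complex structure,
induces chain homotopy equivalences on $C(F_0)$ for all $F_0\subset
F$. They commute with inclusions and preserve $\x$. If the data of
$F_0$ do not move, the map on $C(F_0)$ is the identity.
\end{lemma}

\begin{proof}
Use the continuation maps and homotopies of \cite[Section 9]{L1},
allowing double points as in \cite{L2} and weighting each curve by
$t^Jv^\delta$; compare \cite[Section 3]{KMVW}. The exponents are
nonnegative and additive for the same reasons as above. After applying
an ambient isotopy, we may assume that nothing moves near the $x_i$. A
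curve which starts at $x_i$ is then trivial there, because otherwise
it would cover a boundary region. This gives the remaining assertions.
\end{proof}

Call a diagram {\em nice} if each interior region is a bigon or a
rectangle. In a nice diagram $e(D)\geq0$ for all nonnegative $D$.

\begin{lemma}\label{lemma: nice}
Any diagram can be made nice by an isotopy of $h$ rel boundary.
\end{lemma}

\begin{proof}
This is Plamenevskaya's observation \cite{Pl} on the algorithm of
Sarkar and Wang~\cite{SW}; see \cite{Ju} for the sutured form of the
algorithm. It uses finger moves of the $\beta$-curves, and calls for a
handleslide only when a finger follows a whole $\beta$-curve without
meeting a boundary region. Here each side of each $\beta_i$ meets a
boundary region at $x_i$, so this does not occur.
\end{proof}

The {\em planar complex} $\Cb(F)$ is the specialization of $C(F)$ at
$t=0$, $v=1$. Its homology is denoted $\Hb(F)$. A {\em polygon} from
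$\y$ to $\z$ is an orientation-preserving immersion of a disk with
$2k$ convex corners which changes $k$ points of $\y$ into $k$ points
of $\z$. It {\em splits} if those $k$ points of $\y$ lie in one cycle,
and this cycle is replaced by $k$ cycles. It may cover other points of
$\y$.

\begin{lemma}\label{lemma: planar}
The differential of $\Cb(F)$ counts the polygons which split.
\end{lemma}

\begin{proof}
Suppose that $X$ has $m$ components. Then $\chi(X)\leq m$. The
permutations of $\y$ and $\z$ differ by a product of at most $n-m$
transpositions, so $|\z|-|\y|\leq n-m$. Thus $J=0$ if and only if all
components are disks and $|\z|-|\y|=n-m$. In index one, exactly one
component is nontrivial. If it has degree $k$ over the strip, then
\eqref{eq: index} gives $e(D)=1-k/2$. For a split structure, by the
Riemann--Hurwitz formula, this says that its projection to $\Sigma$ is
an immersion with convex corners.

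Conversely, a polygon has a degree $k$ holomorphic map to the strip
with the prescribed ends, unique up to translation. These disks are
regular, so the count is the same for nearby almost complex
structures.
\end{proof}

Regard a generator as the product of its cycles, with each $x_i$ equal
to $1$. By Lemma~\ref{lemma: planar}, the differential of $\Cb(F)$
obeys the Leibniz rule. In particular, if $F\sqcup F'$ is a diagram,
there is a chain map $\Cb(F)\otimes\Cb(F')\to\Cb(F\sqcup F')$, and
these products are associative and commutative with unit $\x$.

\section{Well-definition of the lifted class}\label{section: well-defined}

\begin{thm}\label{thm: invariance}
The ideal $I(S,P,h)$ depends only on $(M,\Gamma,\xi)$. For any basis
of any partial open book, it equals the annihilator of $[\x]$ in the
diagram consisting of $N$ copies of each basis arc, for all large $N$.
\end{thm}

We then write it as $I(M,\Gamma,\xi)$. The proof occupies this
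section.

\subsection{Change of arcs}

The following lemma takes the place of handleslide invariance. It is
modeled on the elimination of a side of a triangle in \cite{KMVW}.

\begin{lemma}\label{lemma: split}
Let $R\subset P$ be a disk whose boundary consists of $k\geq1$ arcs
$a_0,\dots,a_{k-1}$ of a diagram $F$, in counterclockwise order,
separated by intervals of $\bdry S$. Suppose that the interior of $R$
misses $F$. Put $F_0=F-\{a_0,\dots,a_{k-1}\}$ and $F_1=F-\{a_0\}$.

After an isotopy of $h$, there is a generator $w$ of
$\{a_0,\dots,a_{k-1}\}$ such that $\bdry(w\y)=w\,\bdry\y$ for all
$\y\in C(F_0)$, and there is a subcomplex $T\subset C(F)$ which
contains $C(F_0\cup\{a_0\})$ and deformation retracts onto
$$C(F_1)\oplus w\,C(F_0).$$
There is a splitting polygon from $w$ to $\x$.
\end{lemma}

\begin{proof}
Indices are taken mod $k$. Let $a_j$ run from $q_j$ to $p_j$ in the
orientation of $\bdry R$. Then $b_j$ enters $R$ at $p_j$, and leaves
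$q_j$ outside $R$. First make $F_0$ nice. Next push $b_j$ along the
interval from $p_j$ to $q_{j+1}$, just across $a_{j+1}$. This creates
a point $r_j\in b_j\cap a_{j+1}$ such that the small triangle
$p_jr_jq_{j+1}$ is a boundary region.

Let $w=(r_0,\dots,r_{k-1})$. Removing the $k$ triangles from $R$ and
from $h(R)$ gives two embedded splitting polygons $R^\circ$ and $R'$
from $w$ to $\x$.

For a nonnegative domain from $\y$ to $\z$, let $m(p_j)$ and $m(q_j)$
be the wedge multiplicities. The two quadrants at $r_j$ adjacent to
the triangle are the wedges at $p_j$ and $q_{j+1}$. Therefore
\begin{equation}\label{eq: r}
r_j\in\y-\z\quad\Longrightarrow\quad m(p_j)+m(q_{j+1})\geq1.
\end{equation}

\s\n{\bf Step 1: the subcomplex $T$.} For $1\leq j\leq k$, let $T_j$
be spanned by the generators which contain $x_1,\dots,x_{j-1}$ and
$r_j,\dots,r_{k-1}$. Then $T_k=C(F_0\cup\{a_0\})$. Put
$T=C(F_1)+\sum_jT_j$.

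Consider a nonnegative domain from $\y\in T_j$ to some $\z\notin
C(F_1)$. Since $x_0\notin\z$, we have $m(q_k)=0$. Suppose that
$m(q_{i+1})=0$, where $j\leq i<k$. By \eqref{eq: r}, either $r_i\in\z$
or $m(p_i)=1$. In both cases $m(q_i)=0$, by \eqref{eq: wedge}. By
descending induction all the $m(q_i)$ vanish, and $\z$ contains $r_i$
or $x_i$ for each $j\leq i<k$. If $r_i\in\z$, then $x_{i+1}\notin\z$,
because both points lie on $a_{i+1}$. So $\z\in T_i$ for some $i\geq
j$, and $T$ is a subcomplex.

\s\n{\bf Step 2: the generator $w$.} Consider an index one curve from
$w\y$ to $\z$, with domain $D$. If $\z$ contains $w$, then the curve
is trivial at the $r_j$ and is a curve of $F_0$ with the same weight.

Otherwise, by \eqref{eq: r}, some $m(p_i)$ or $m(q_i)$ is $1$. If
$m(p_i)=1$, then $x_i\in\z$, so $r_{i-1}\notin\z$ and $m(q_i)=0$.
Hence $m(p_{i-1})=1$. Likewise $m(q_i)=1$ implies $m(q_{i+1})=1$. Thus
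$\z$ contains $x_0,\dots,x_{k-1}$, and $D=R^\circ+D'$ or $D=R'+D'$,
where $D'$ is a domain of $F_0$.

Each interior region of $F_0$ has a side on an $a$-arc of $F_0$, which
misses $R^\circ$, and a side on a $b$-arc of $F_0$, which misses $R'$.
So $D'\geq0$, and $e(D')\geq0$ because $F_0$ is nice. By
\eqref{eq: index},
$$n-\chi(X)=1-2e(D)=k-1-2e(D')\leq k-1.$$
On the other hand, $n-\chi(X)$ is the sum over the components of $X$
of the nonnegative numbers $\deg-\chi$. One boundary circle of $X$
passes through all the $r_j$, so its component contributes at least
$k-1$, with equality only for a disk of degree $k$. This component is
therefore $R^\circ$ or $R'$. It has index one, so the other components
are trivial. The two resulting curves have weight $1$ and cancel.
Hence $\bdry(w\y)=w\,\bdry\y$.

\s\n{\bf Step 3: the quotient $Q=T/(C(F_1)\oplus w\,C(F_0))$ is
contractible.} A generator of $Q$ lies in a unique $T_j$. It has a
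point $u\in a_j\cap b_l$, where $b_l$ is $b_0$ or a $b$-arc of $F_0$,
and $u\neq x_0,r_0$. It is determined by $u$ and by its points on the
$a$-arcs of $F_0$. The possible points $u\in b_l$ are the endpoints of
the components of $b_l\cap R$, except for the segment of $b_0$ from
$p_0$ to $r_0$.

Choose a 2-form $d\lambda$ which vanishes on $R$ and is positive
elsewhere, and primitives $f_i$ and $g_i$ of $\lambda$ on $a_i$ and
$b_i$. Give $y\in b_i\cap a_j$ the action $g_i(y)-f_j(y)$. The point
$x_i$ has two candidate values, one at each endpoint. For arcs of
$F_0$ take the smaller one, and for $a_1,\dots,a_{k-1}$ take the value
at $p_i$. By Step 1, the corners $q_i$ do not occur in $Q$. By Stokes'
theorem, a term in the differential of $Q$ preserves the total action
if its domain lies in $R$, and lowers it otherwise.

A domain contained in $R$ has no boundary on the $a$-arcs of $F_0$. So
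it fixes the points on those arcs, and moves $u$ to the other endpoint
$u'$ of its component of $b_l\cap R$. Conversely, take such a
component, with $u\in a_j$ preceding $u'\in a_i$ along
$a_1,a_2,\dots,a_k$. It cuts off from $R^\circ$ exactly one domain of
this kind, namely the embedded polygon with corners
$$u,\ p_j,\ r_j,\ \dots,\ p_{i-1},\ r_{i-1},\ u'.$$
This polygon splits and covers no other point of the generator, so it
has weight $1$. The action-preserving part of the differential thus
matches the generators of $Q$ in pairs. Hence $Q$ is contractible.
Since $Q$ is free, the lemma follows.
\end{proof}

Composing the retraction with the projection to $C(F_1)$ and undoing
the isotopy, we get a chain map $C(F_0\cup\{a_0\})\to C(F_1)$ whose
restriction to $C(F_0)$ is homotopic to the inclusion. We call the
passage from $F_0\cup\{a_0\}$ to $F_1$ a {\em replacement} of $a_0$.

\begin{lemma}\label{lemma: copies}
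Let $\A$ be a filling system, let $F$ be a possibly empty diagram of
copies of $\A$, and let $F'\supset F$ be any diagram. A sequence of
replacements of arcs not in $F$, followed by an isotopy fixing $F$,
turns $F'$ into a diagram $F''$ of copies of $\A$. Consequently there
is a chain map $C(F')\to C(F'')$ whose restriction to $C(F)$ is
homotopic to the inclusion.
\end{lemma}

\begin{proof}
Push $\A$ off $F$ and make it transverse to $F'$. If $F'$ meets an arc
$e\in\A$, take the intersection point nearest to an endpoint of $e$,
say on $a_0$. Cut $a_0$ there and lead the two new ends along $e$ to
$\bdry S$. The two new arcs, together with $a_0$, bound a disk as in
Lemma~\ref{lemma: split}. This replacement lowers the number of
intersections with $\A$. So we may assume that $F'$ is disjoint from
$\A$.

Each arc of $F'$ now cuts off, from a component of $P-\A$, a disk
without frontier. Among the arcs which are not parallel to an arc of
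$\A$, choose an arc $a_0$ and such a disk which is innermost. The part
of this disk adjacent to $a_0$, after cutting along $F'$, has all of
its other sides parallel to arcs of $\A$. Replace $a_0$ by push-offs
of those sides. After finitely many steps all arcs are parallel to
arcs of $\A$, and we isotop them into the bands.
\end{proof}

The new copies may be moved freely in the bands, provided that the
order of all copies is kept. In particular, they can be placed in any
given dense set of positions.

\subsection{Stabilization}

Let $(S',P',h')$ be the stabilization along an arc $c$ which is
disjoint from a filling system $\A$, and let $e$ be the cocore of the
new handle. Then $\A\cup\{e\}$ is a filling system for the new book.

\begin{lemma}\label{lemma: stab}
Let $F$ be a diagram of copies of $\A$, and $E$ a diagram of copies of
$e$. The complex $C(F)$ is the same in the two books. After an
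isotopy,
$$C(F\cup E)=C(F)\otimes_\Lambda C(E),$$
and $\Lambda\x$ is a direct summand of the complex $C(E)$.
\end{lemma}

\begin{proof}
The twist $\tau_\gamma$ fixes the arcs of $F$ and takes their old
images to their new ones. This proves the first statement. We make $F$
nice.

The diagram $E$ lies in an annular neighborhood $N$ of $\gamma$, which
misses the $a$-arcs of $F$. We may draw its $a$-arcs as radial
segments, and its $b$-arcs as a thin bundle of spirals going once
around. Then $b_i$ meets $a_j$ once for each $j\neq i$, and meets
$a_i$ only at its ends. All interior regions of $E$ are rectangles.
The $b$-arcs of $E$ meet no $a$-arc of $F$, so every generator of
$F\cup E$ is the union of a generator of $F$ and one of $E$.

Let $D$ be the domain of an index one curve. No $b$-arc of $F$ enters
the bundle, and halfway along it the bundle has boundary regions on
both sides. So the part of $\bdry D$ on the curves of $E$ is a cycle
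with zero winding number in $N$. It bounds a domain $D_E\subset N$,
and $e(D_E)=0$. The difference $D-D_E$ is a domain of $F$. It is
nonnegative, since each interior region of $F$ has a side outside $N$.
Thus $e(D)\geq0$, and $n-\chi(X)\leq1$ by \eqref{eq: index}.

The nontrivial component is therefore a disk of degree one or two. It
cannot involve both $F$ and $E$, since it would then have a corner on
a $b$-arc of $E$ and an $a$-arc of $F$. The points of a generator of
$E$ lie in boundary regions of $F$, and the points of a generator of
$F$ lie outside $N$. So the weights are those of $C(F)$ and $C(E)$,
and we obtain the tensor product.

Finally, a rectangle of $E$ which ends at $\x$ starts at the generator
which transposes two arcs and otherwise agrees with $\x$. There are
exactly two such rectangles, namely the polygons $R^\circ$ and $R'$
for the band between the two arcs, and they cancel. So the coefficient
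of $\x$ is a chain map $C(E)\to\Lambda$.
\end{proof}

\begin{cor}\label{cor: stab}
Let $F$ be a possibly empty diagram of copies of $\A$. For every
diagram $F'\supset F$ in either of the two books, there are a diagram
$F''\supset F$ in the other and a chain map $C(F')\to C(F'')$ whose
restriction to $C(F)$ is homotopic to the inclusion.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lemma: copies} to $\A$ or to $\A\cup\{e\}$. In the
second case, project away the factor $C(E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: invariance}]
A chain map which takes $[\x]$ to $[\x]$ can only enlarge its
annihilator. So (G3) and Corollary~\ref{cor: stab}, with $F$ empty,
show that $I$ is independent of the book. By
Lemma~\ref{lemma: copies}, $I$ is the union of the annihilators for
$N$ copies of a basis. These increase with $N$, and $\Lambda$ is
Noetherian.
\end{proof}

\section{Properties of the lifted class}\label{section: properties}

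\begin{prop}\label{prop: lift}
If $f\in I(M,\Gamma,\xi)$, then $f(1,0)\,\EH(M,\Gamma,\xi)=0$. Hence
Theorem~\ref{thm: main}(1) holds.
\end{prop}

\begin{proof}
Suppose that $f(1,0)=1$ and that $f\x$ bounds in $C(F)$. Setting $t=1$
and $v=0$, we see that $\EH$ vanishes for the submanifold presented by
$(S,N(F),h)$. The gluing theorem of \cite{HKM2} says that if $\EH$
vanishes for a submanifold with convex boundary, then it vanishes for
$M$.
\end{proof}

In the same way, setting $t=v=0$ shows that $I\subset(t,v)$ when the
spectral order is positive. So $\tEH$ is nonzero in that case as well.

\begin{prop}\label{prop: ot}
If $\xi$ is overtwisted, then $I(M,\Gamma,\xi)=\Lambda$.
\end{prop}

\begin{proof}
By \cite[Proposition 4.1]{HKM}, some partial open book has an arc $a$
which is sent to the left at one endpoint. Take $F=\{a\}$. Put $h(a)$
in minimal position, and then turn it to the right at that endpoint.
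This creates a point $y$ and a bigon from $y$ to $x$. There is no
other bigon starting at $y$. For a single arc all weights are $1$, so
$\bdry y=x$.
\end{proof}

\begin{prop}\label{prop: monotone}
If $M'\subset M$ has convex boundary, or if $M'$ is obtained from $M$
by Legendrian surgery, then $I(M')\subset I(M)$.
\end{prop}

\begin{proof}
In the first case, push $M'$ into the interior. By
Lemma~\ref{lemma: extend}, every diagram for $M'$ is then a diagram
for $M$.

In the second case we may assume that the surgery is along a knot. As
in the proof of \cite[Proposition 4.4]{HKM}, there are books $(S,P,h)$
for $M$ and $(S,P,\tau_\gamma\circ h)$ for $M'$, where $\gamma$ meets
some properly embedded arc once. Given a diagram $\{a_i\}$, put
$b_i=h(a_i)$ and $b_i'=\tau_\gamma(b_i)$. Write $C(a,b')$, $C(a,b)$
and $C(b,b')$ for the complexes of the three pairs.

We use Baldwin's comultiplication \cite{Ba}, in the triple diagram of
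that proof, with double points allowed. Give an index zero triangle
from $\y$ to $\z\otimes\z'$ the weight $t^Jv^\delta$, where
$$J=\tfrac12\bigl(2n-\chi(X)+|\y|-|\z|-|\z'|\bigr).$$
Gluing $n$ triangles to $\bdry X$ gives a branched cover of a pair of
pants, and again $J=\sum(g+p-1)\geq0$. Both exponents are additive
under gluing strips. So we obtain a chain map
$$C(a,b')\to C(a,b)\otimes_\Lambda C(b,b').$$
The placement of the suture forces the only curve starting at $\x$ to
be the union of the small triangles. Hence $\x\mapsto\x\otimes\x$.

It remains to find a chain map $C(b,b')\to\Lambda$ with $\x\mapsto1$.
The arcs $b_i$ form a diagram in the open book $(S,\tau_\gamma)$,
which is a stabilization of an open book $(S_0,\mathrm{id})$. By
Corollary~\ref{cor: stab} and Lemma~\ref{lemma: copies}, $C(b,b')$
maps to the complex of a diagram of copies in $(S_0,\mathrm{id})$,
preserving $[\x]$. In that diagram each arc meets its image at the
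endpoints and at one further point, and meets no other image. The two
bigons cancel, so the differential is zero. We take the coefficient of
$\x$.
\end{proof}

\section{Universally tight contact structures}\label{section: ut}

\begin{thm}\label{thm: ut}
If $(M,\Gamma,\xi)$ is universally tight, then $[\x]\neq0$ in $\Hb(F)$
for every diagram $F$ in every partial open book of $M$.
\end{thm}

This gives $f(0,1)=0$ for all $f\in I$, which is
Theorem~\ref{thm: main}(3). The planar complex of a disjoint union is
a tensor product, so we assume that $M$ is connected. From now on we
use only the planar complex, and all books have $P=S$.

\subsection{Gradings}

A {\em grading} of $(S,h)$ is a homotopy class of trivializations of
$TS$ for which every properly embedded arc $a$ has the same winding
number as $h(a)$.

The manifold $U$ of the book is obtained, up to homotopy, from $S$ by
attaching 2-cells along the loops $a\cup h(a)$, for $a$ in a filling
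system, and then 3-cells. For any trivialization, the differences of
winding numbers form a cocycle which represents the Euler class of the
contact structure, up to sign. Changing the trivialization by an
element of $H^1(S)$ changes this cocycle by the corresponding
coboundary. So if the Euler class is zero and $U$ is simply connected,
there is exactly one grading. A grading extends uniquely to a
stabilization, by requiring $\gamma$ to have winding number zero, and
every grading of a stabilization arises in this way.

Given a grading, lift the directions of $a_i$ and $b_i$ to real angle
functions $\theta_{a_i}$ and $\theta_{b_i}$, so that
$-\pi<\theta_{b_i}-\theta_{a_i}<0$ at both endpoints. For $y\in
b_i\cap a_j$ put
$\nu(y)=\lceil(\theta_{b_i}(y)-\theta_{a_j}(y))/\pi\rceil$, and define
$$\deg\y=\sum_{y\in\y}\nu(y)+n-|\y|.$$
This is independent of the lifts, is additive over cycles, and
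vanishes on $\x$. By the Gauss--Bonnet formula, a domain $D$ lowers
$\sum\nu$ by $2e(D)$. So a curve lowers $\deg$ by
$\operatorname{ind}-2J$. Thus the differential of $\Cb(F)$ has degree
$-1$, and the maps of Lemma~\ref{lemma: isotopy} have degree zero.

The generator $w$ of Lemma~\ref{lemma: split} has degree $1$. In the
diagram $E$ of Lemma~\ref{lemma: stab} we have $\nu=0$ at every point,
so all generators other than $\x$ have positive degree.

\subsection{The universal cover}

Say that a class in $\Hb(F)$ {\em dies} if it maps to zero in
$\Hb(F')$ for some $F'\supset F$. A graded book is {\em connective} if
the following hold for every diagram $F$.
\be
\item[(i)] $[\x]\neq0$ in $\Hb(F)$.
\item[(ii)] Every class in $\Hb_d(F)$ with $d<0$ dies, and every class
in $\Hb_0(F)$ dies after adding a multiple of $[\x]$.
\ee

\begin{lemma}\label{lemma: check}
It suffices to check (i) and (ii) for the diagrams of copies of one
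filling system.
\end{lemma}

\begin{proof}
For (i) this is Lemma~\ref{lemma: copies}. For (ii), by the same
lemma, it is enough to consider one replacement. In the notation of
Lemma~\ref{lemma: split}, suppose that $F_1$ satisfies (ii), and let
$z\in\Hb_d(F_0\cup\{a_0\})$ with $d\leq0$. In $\Hb(F)$ we have
$$z=z_1+wz_2,\qquad z_1\in\Hb_d(F_1),\quad z_2\in\Hb_{d-1}(F_0).$$
By hypothesis $z_1+\epsilon[\x]$ dies for some $\epsilon\in\F$, with
$\epsilon=0$ if $d<0$. The class $z_2$ dies too, since $F_0\subset
F_1$ and $d-1<0$.

Choose a filling system of which all arcs of $F$ are copies. By
Lemma~\ref{lemma: copies}, the two classes die after adding copies of
this system to $F_1$ and to $F_0$, respectively. We may take the added
copies to be disjoint from $F$ and from each other. Add all of them to
$F$. Since $\bdry w=0$, the Leibniz rule shows that $wz_2$ dies. Hence
so does $z+\epsilon[\x]$.
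\end{proof}

\begin{lemma}\label{lemma: sphere}
Every open book of the tight $S^3$ is connective.
\end{lemma}

\begin{proof}
The disk is connective by Lemma~\ref{lemma: check}, applied to the
empty filling system. By Giroux's theorem \cite{Gi}, it suffices to
show that a graded book is connective if and only if its stabilization
is. Since $P=S$, there is a filling system disjoint from the
stabilizing arc. By Lemma~\ref{lemma: stab} we have $\Hb(F\cup
E)=\Hb(F)\otimes\Hb(E)$, and $\Hb(E)$ is $\F[\x]$ plus classes of
positive degree. Here $\F[\x]$ denotes the span of $[\x]$. So (i) and
(ii) for copies pass from the book to its stabilization, by
Lemma~\ref{lemma: copies}. They pass back by
Corollary~\ref{cor: stab}. Now apply Lemma~\ref{lemma: check}.
\end{proof}

Suppose that $M$ is universally tight. By Lemma~\ref{lemma: extend},
extend the given partial open book to an open book $(S,h)$ of $M^+$.
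This does not change $\Cb(F)$. Let $G=\pi_1(M)$. The universal cover
$U$ of $M^+$ has an open book $(\widetilde S,\widetilde h)$, where
$\widetilde S\to S$ is a connected $G$-cover and $\widetilde h$ is the
lift of $h$ which fixes $\bdry\widetilde S$.

The group $H_2(U)$ is generated by embedded spheres, on which the
Euler class vanishes by tightness. So $(\widetilde S,\widetilde h)$
has a unique grading. By uniqueness, $G$ preserves degrees.

\begin{prop}\label{prop: cover}
The book $(\widetilde S,\widetilde h)$ is connective.
\end{prop}

\begin{proof}
Let $F$ be a diagram in $\widetilde S$, and let $S_1$ be a compact set
containing its arcs and their images. Apply
Lemma~\ref{lemma: separate}. The moves do not change the graded
complex $\Cb(F)$, and they end with $F$ inside an open book of the
tight $S^3$. By Lemma~\ref{lemma: sphere}, (i) and (ii) hold for $F$
in the final book.

At each move the stabilizing arc is disjoint from $F$. So there is a
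filling system, disjoint from that arc, of which the arcs of $F$ are
copies. By Corollary~\ref{cor: stab}, a class in $\Hb(F)$ dies before
the move if and only if it dies after it.
\end{proof}

\subsection{Descent}

A cycle bounding $\x$ in $S$ need not lift to $\widetilde S$, because
the different cycles of a generator can be lifted independently. We
therefore construct a cocycle upstairs which does not depend on these
choices.

\begin{proof}[Proof of Theorem~\ref{thm: ut}]
Let $F=\{a_1,\dots,a_n\}$. We construct a linear function
$\epsilon:\Cb(F)\to\F$ with $\epsilon\circ\bdry=0$ and
$\epsilon(\x)=1$.

\s\n{\bf Step 1: lifting cycles.} Let $\kappa$ be a cycle of a
generator, with points $y_r\in b_{i_r}\cap a_{i_{r+1}}$ for
$r\in\Z/m\Z$. A lift $\widetilde a_{i_1}$ determines the lift
$\widetilde h(\widetilde a_{i_1})$ of $b_{i_1}$, hence a lift of
$y_1$, hence a lift of $a_{i_2}$, and so on. We return to a translate
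of $\widetilde a_{i_1}$. We say that $\kappa$ {\em lifts} if we return
to $\widetilde a_{i_1}$ itself. In that case $G$ acts freely and
transitively on the lifts of $\kappa$.

A splitting polygon from $\kappa$ cuts $\kappa$ into $k$ consecutive
segments, and closes up each segment by one new corner. Lift the
polygon to $\widetilde S$. The cycle formed from a segment lifts if
and only if the lift of that segment which starts at one corner of the
lifted polygon ends at the next corner. Hence all $k$ new cycles lift
if and only if $\kappa$ lifts and the polygon is the projection of a
splitting polygon from a given lift of $\kappa$. In the latter case
that polygon is unique.

We set $\epsilon=0$ on every generator which has a cycle that does not
lift. By the above, such generators span a subcomplex.

A {\em monomial} is a generator of $\Cb(F)$ together with a lift of
each of its cycles other than the $x_i$. Write it as
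$\mathbf m=\widetilde\kappa_1\cdots\widetilde\kappa_r$. The index sets
$B_1,\dots,B_r\subset\{1,\dots,n\}$ of these cycles are disjoint. The
group $G^r$ acts freely on the monomials over a given generator. We
define $\bdry\mathbf m$ by the Leibniz rule, counting splitting
polygons in $\widetilde S$. It is a sum of monomials, and $\bdry^2=0$.
It suffices to find a function $\epsilon$ on monomials which is
invariant under the groups $G^r$, vanishes on each $\bdry\mathbf m$,
and is $1$ on the empty monomial.

\s\n{\bf Step 2: the models.} Extend $F$ to a filling system $\A$ of
$S$. Choose disjoint countable dense sets
$Q_1,\dots,Q_n\subset(-1,1)-\{0\}$. Let $\A_i$ consist of all lifts of
$a_i$ and of the copies $e\times\{s\}$, for $e\in\A$ and $s\in Q_i$.
We take $h$ to be a small shear to the right near $\bdry S$, and
generic elsewhere. Then every finite subset of $\bigcup_i\A_i$ is a
diagram in $\widetilde S$.

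For a nonempty set $B\subset\{1,\dots,n\}$, let $\K(B)$ be the union
of the complexes $\Cb(F')$ over all finite $F'\subset\bigcup_{i\in
B}\A_i$. It is a graded complex with a $G$-action, and we write $1$
for its contact generator. By Lemma~\ref{lemma: copies} and density, a
class which dies in $\widetilde S$ already dies in $\K(B)$. So
Proposition~\ref{prop: cover} gives
\begin{equation}\label{eq: connective}
H_d(\K(B))=0\ \mbox{ for } d<0,\qquad H_0(\K(B))=\F\cdot1\neq0.
\end{equation}
If $B'$ and $B''$ are disjoint subsets of $B$, the product is a
$G$-equivariant chain map $\K(B')\otimes\K(B'')\to\K(B)$.

For a monomial $\mathbf m$ as above, put
$$\K_{\mathbf m}=\K(B_1)\otimes\dots\otimes\K(B_r).$$
This complex has an action of $G^r$ and contains $\mathbf m$. By the
K\"unneth formula it also satisfies \eqref{eq: connective}. If
$\mathbf m'$ occurs in $\bdry\mathbf m$, then each index set of
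$\mathbf m'$ lies in one of the $B_s$. Multiplication therefore gives
a unital chain map $\mu:\K_{\mathbf m'}\to\K_{\mathbf m}$. It is
equivariant when the $s$-th factor of $G^r$ acts diagonally on the
factors which lie in $B_s$. By associativity and commutativity, a
composite of such maps is again the multiplication map.

\s\n{\bf Step 3: the induction.} We define $\epsilon(\mathbf m)\in\F$,
zero unless $\deg\mathbf m=0$. For $\deg\mathbf m\leq0$ we also define
$\eta(\mathbf m)\in\K_{\mathbf m}$, of degree $\deg\mathbf m+1$, such
that
\begin{equation}\label{eq: homotopy}
\bdry\eta(\mathbf m)=c(\mathbf m)+\epsilon(\mathbf m)\cdot1,
\qquad\mbox{where}\quad
c(\mathbf m)=\mathbf m+\sum_{\mathbf m'\in\bdry\mathbf m}\mu\,\eta(\mathbf m').
\end{equation}
We require $\epsilon$ to be invariant and $\eta$ to be equivariant
under $G^r$. For the empty monomial take $\epsilon=1$ and $\eta=0$.

There are finitely many orbits of monomials, so we can use induction
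on the degree. Suppose that $\deg\mathbf m\leq1$ and that
\eqref{eq: homotopy} holds in lower degrees. Then
\begin{equation}\label{eq: obstruction}
\bdry c(\mathbf m)=\bdry\mathbf m+\sum_{\mathbf m'\in\bdry\mathbf m}
\Bigl(\mathbf m'+\epsilon(\mathbf m')\cdot1+
\sum_{\mathbf m''\in\bdry\mathbf m'}\mu\,\eta(\mathbf m'')\Bigr)
=\epsilon(\bdry\mathbf m)\cdot1.
\end{equation}
The double sum vanishes because $\bdry^2\mathbf m=0$.

If $\deg\mathbf m\leq0$, the right side of \eqref{eq: obstruction} is
zero for degree reasons. So $c(\mathbf m)$ is a cycle of nonpositive
degree. By \eqref{eq: connective} we can solve \eqref{eq: homotopy}
for $\eta(\mathbf m)$ and $\epsilon(\mathbf m)$. We do this for one
monomial in each orbit, and extend by the action of $G^r$. The action
is free and $c$ is equivariant, so the extension is well defined and
satisfies \eqref{eq: homotopy}.

If $\deg\mathbf m=1$, then \eqref{eq: obstruction} shows that
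$\epsilon(\bdry\mathbf m)\cdot1$ is a boundary in $\K_{\mathbf m}$.
Since $1$ is not a boundary, $\epsilon(\bdry\mathbf m)=0$. In all
other degrees $\epsilon(\bdry\mathbf m)=0$ automatically. This is the
function required in Step 1.
\end{proof}

Together with Theorem~\ref{thm: invariance} and
Section~\ref{section: properties}, this proves
Theorem~\ref{thm: main}.

\begin{proof}[Proof of Corollaries~\ref{cor: covers} and \ref{cor: surgery}]
A finite cover of a universally tight structure is universally tight,
so its lifted class is nonzero. Conversely, suppose that the universal
cover contains an overtwisted disk. Since $\pi_1(M)$ is residually
finite \cite{He,MT}, the disk embeds in a finite cover, where $\tEH=0$.
Corollary~\ref{cor: surgery} follows from parts (3), (4) and (2) of
Theorem~\ref{thm: main}, in that order.
\end{proof}

\section{Examples}\label{section: examples}

\n{\bf Example 1:} Stein fillable structures. The end of the proof of
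Proposition~\ref{prop: monotone} shows that $I=0$ for an open book
with trivial monodromy, with a Darboux ball removed. Every Stein
fillable structure is obtained from such a book by Legendrian surgery,
so it also has $I=0$.

\s\n{\bf Example 2:} Vanishing $\EH$. The structures $\ker(\cos(2\pi
nz)\,dx-\sin(2\pi nz)\,dy)$ on $T^3$ with $n\geq2$ have $\EH=0$ by
\cite{GHV}. They are universally tight, so $\tEH\neq0$. The same holds
for universally tight structures with separating Giroux torsion, where
even the twisted class vanishes \cite{GH}, and for the universally
tight examples of \cite{Gh} and \cite{Ma}.

\s\n{\bf Example 3:} Honda's handlebody. The tight genus four
handlebody of \cite{Ho} has an overtwisted Legendrian surgery. By
Propositions~\ref{prop: ot} and \ref{prop: monotone}, its ideal is
$\Lambda$. So $\tEH$, like every invariant with these two properties,
vanishes on some tight contact structure.

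\s The cocycle in Theorem~\ref{thm: ut} is defined on a complex which
counts polygons with double points, so the proof does not apply at
$v=0$. We do not know whether the spectral order itself is positive
for every universally tight contact structure.

\begin{thebibliography}{KMVW}

\bibitem[Ba]{Ba} J.\ Baldwin, \textit{Comultiplicativity of the
Ozsv\'ath--Szab\'o contact invariant}, Math.\ Res.\ Lett.\ 15 (2008).

\bibitem[Co]{Co} V.\ Colin, \textit{Chirurgies d'indice un et
isotopies de sph\`eres dans les vari\'et\'es de contact tendues},
C.\ R.\ Acad.\ Sci.\ Paris 324 (1997).

\bibitem[EM]{EM} S.\ Eilenberg and S.\ MacLane, \textit{Acyclic
models}, Amer.\ J.\ Math.\ 75 (1953).

\bibitem[El]{El} Y.\ Eliashberg, \textit{Contact 3-manifolds twenty
years since J.\ Martinet's work}, Ann.\ Inst.\ Fourier 42 (1992).

\bibitem[EGH]{EGH} Y.\ Eliashberg, A.\ Givental and H.\ Hofer,
\textit{Introduction to symplectic field theory}, Geom.\ Funct.\
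Anal., Special Volume (2000).

\bibitem[Gh]{Gh} P.\ Ghiggini, \textit{Infinitely many universally
tight contact manifolds with trivial Ozsv\'ath--Szab\'o contact
invariants}, Geom.\ Topol.\ 10 (2006).

\bibitem[GH]{GH} P.\ Ghiggini and K.\ Honda, \textit{Giroux torsion
and twisted coefficients}, arXiv:0804.1568.

\bibitem[GHV]{GHV} P.\ Ghiggini, K.\ Honda and J.\ Van Horn-Morris,
\textit{The vanishing of the contact invariant in the presence of
torsion}, arXiv:0706.1602.

\bibitem[Gi]{Gi} E.\ Giroux, \textit{G\'eom\'etrie de contact: de la
dimension trois vers les dimensions sup\'erieures}, Proc.\ ICM
(Beijing, 2002), Vol.\ II.

\bibitem[He]{He} J.\ Hempel, \textit{Residual finiteness for
3-manifolds}, Ann.\ of Math.\ Stud.\ 111 (1987).

\bibitem[Ho]{Ho} K.\ Honda, \textit{Gluing tight contact structures},
Duke Math.\ J.\ 115 (2002).

\bibitem[HKM]{HKM} K.\ Honda, W.\ Kazez and G.\ Mati\'c, \textit{The
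contact invariant in sutured Floer homology}, Invent.\ Math.\ 176
(2009). Statement numbers refer to arXiv:0705.2828, version of
September 2007.

\bibitem[HKM2]{HKM2} K.\ Honda, W.\ Kazez and G.\ Mati\'c,
\textit{Contact structures, sutured Floer homology and TQFT},
arXiv:0807.2431.

\bibitem[Ju]{Ju} A.\ Juh\'asz, \textit{Floer homology and surface
decompositions}, Geom.\ Topol.\ 12 (2008).

\bibitem[JK]{JK} A.\ Juh\'asz and S.\ Kang, \textit{Spectral order for
contact manifolds with convex boundary}, arXiv:1601.05602.

\bibitem[KMVW]{KMVW} \c{C}.\ Kutluhan, G.\ Mati\'c, J.\ Van
Horn-Morris and A.\ Wand, \textit{Filtering the Heegaard Floer contact
invariant}, arXiv:1603.02673.

\bibitem[LW]{LW} J.\ Latschev and C.\ Wendl, \textit{Algebraic torsion
in contact manifolds}, with an appendix by M.\ Hutchings, Geom.\
Funct.\ Anal.\ 21 (2011).

\bibitem[L1]{L1} R.\ Lipshitz, \textit{A cylindrical reformulation of
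Heegaard Floer homology}, Geom.\ Topol.\ 10 (2006).

\bibitem[L2]{L2} R.\ Lipshitz, \textit{Heegaard Floer homology, double
points and nice diagrams}, CRM Proc.\ Lecture Notes 49 (2009).

\bibitem[Ma]{Ma} P.\ Massot, \textit{Infinitely many universally tight
torsion free contact structures with vanishing Ozsv\'ath--Szab\'o
contact invariants}, Math.\ Ann.\ 353 (2012).

\bibitem[MT]{MT} J.\ Morgan and G.\ Tian, \textit{The geometrization
conjecture}, Clay Math.\ Monographs 5 (2014).

\bibitem[Pl]{Pl} O.\ Plamenevskaya, \textit{A combinatorial
description of the Heegaard Floer contact invariant}, Algebr.\ Geom.\
Topol.\ 7 (2007).

\bibitem[SW]{SW} S.\ Sarkar and J.\ Wang, \textit{An algorithm for
computing some Heegaard Floer homologies}, Ann.\ of Math.\ 171 (2010).

\bibitem[Wal]{Wal} F.\ Waldhausen, \textit{On irreducible 3-manifolds
which are sufficiently large}, Ann.\ of Math.\ 87 (1968).

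\bibitem[Wa]{Wa} A.\ Wand, \textit{Tightness is preserved by
Legendrian surgery}, Ann.\ of Math.\ 182 (2015).

\end{thebibliography}

\end{document}
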